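\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\partial\bar\partial}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Boundary Regularity of Biholomorphic Maps]{Boundary Regularity of Biholomorphic Maps and the Diederich-Fornaess Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every biholomorphic map between smooth, bounded, pseudoconvex domains in $\mathbb{C}^n$ extends to a smooth diffeomorphism of the closures. No regularity of the Bergman Projection is assumed. In particular, the Diederich-Fornaess Index, the existence of good vector fields, and global regularity are biholomorphic invariants.
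\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $F:\Omega_1\to\Omega_2$ be a biholomorphic map between smooth, bounded, pseudoconvex domains in $\mathbb{C}^n$. Must $F$ extend smoothly to the boundary? Fefferman \cite{Fef} proved that it must when the domains are strictly pseudoconvex. Following Bell and Ligocka \cite{BL}, Bell \cite{Bel} showed that it suffices for the Bergman Projection of one domain to be globally regular, i.e., to preserve smoothness up to the boundary.

This accounts for much of the interest in sufficient conditions for global regularity. One is the existence of the good vector fields of Boas and Straube \cite{BS91,BS93}. Others, beginning with Kohn \cite{Koh99}, involve the Diederich-Fornaess Index, the supremum of those $0<\eta<1$ for which $-(-\rho)^\eta$ is plurisubharmonic for some smooth defining function $\rho$ \cite{DF}. Harrington \cite{Har} showed that good vector fields force the index to be $1$ under a hypothesis on the infinite type points. Liu and Straube \cite{LS} showed that index $1$ implies global regularity when the Levi eigenvalues are comparable.

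Global regularity fails on the worm domain \cite{Bar92,Chr}, so no such condition can settle the mapping problem. Krantz \cite{Kra} and McNeal \cite{McN} have approached it through weighted projections, under additional hypotheses. Smooth extension can fail for domains in complex manifolds \cite{Bar86}, and even continuous extension can fail for piecewise smooth domains in $\mathbb{C}^2$ \cite{Fri}.

We will show that the answer is affirmative in every dimension, with no further hypothesis (Theorem \ref{thm:main}). This has the following consequence.

\begin{cor}\label{cor:inv}
Biholomorphic smooth, bounded, pseudoconvex domains in $\mathbb{C}^n$ have the same Diederich-Fornaess Index. If one of them admits a family of good vector fields, or has a globally regular Bergman Projection, then so does the other.
\end{cor}

The biholomorphic invariance of the index is raised as a question in \cite{Yum}, where invariance under CR diffeomorphisms is proved. The case of index $1$ in $\mathbb{C}^2$ is observed in \cite{LS}.

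As in \cite{BS93} and \cite{Har}, we begin by integrating D'Angelo's form $\alpha$. We do this on analytic discs near the boundary, so that nothing needs to be assumed about the infinite type points (Section \ref{sec:discs}). In Section \ref{sec:KE} we estimate the gradient of the K\"ahler-Einstein potential. This shows that each boundary carries a flow, transverse to its complex tangent space, which nearly preserves the K\"ahler-Einstein metric. Since $F$ is an isometry, we have two such flows on one manifold.

In Section \ref{sec:reflection}, Schwarz reflection shows that the speed of one flow is nearly a quadratic polynomial along the orbits of the other. Reflection is a classical tool in the strictly pseudoconvex case (see \cite{NWY}), but here it takes place in the interior. Section \ref{sec:tube} treats the case in which the polynomial is nearly constant, and Section \ref{sec:inversion} shows that no other case occurs. We deduce continuous extension in Section \ref{sec:cont}. In Section \ref{sec:smooth} we pass from continuity to smoothness, using Bell's argument and Kohn's weighted projections. Section \ref{sec:end} contains the proof of the corollary and some open questions.

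\section{Statement of Main Result}

\begin{thm}\label{thm:main}
Let $\Omega_1,\Omega_2\subset\mathbb{C}^n$ be bounded pseudoconvex domains with $C^\infty$ boundaries. Every biholomorphic map $F:\Omega_1\to\Omega_2$ extends to a $C^\infty$ diffeomorphism of $\overline{\Omega_1}$ onto $\overline{\Omega_2}$.
\end{thm}

The case $n=1$ is classical, so we assume $n\geq2$.

Our estimates are made near a base point whose distance $\delta$ from the boundary is small. The letters $c,C$ denote positive constants independent of the base point. We use three conventions.
\begin{enumerate}
\item $A\lesssim B$ means that $A\leq C_\eps\delta^{-\eps}B$ for \emph{every} $\eps>0$, and $A\approx B$ means $A\lesssim B\lesssim A$. The symbol $O(\cdot)$ has its usual meaning.
\item $R$ is a number with $2\leq R\leq\delta^{-\eps}$, where $\eps>0$ is as small as the statement requires.
\item $\E$ is any quantity with $|\E|\lesssim\delta^cR^C$, where $c$ and $C$ do not depend on $R$ or $\eps$. By decreasing $\eps$, we can make $\E$ smaller than any given power of $1/R$.
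\end{enumerate}

We will often use the gradient estimate of Cheng and Yau \cite{CY75}. Let $B(x,r)$, $r\leq1$, be a ball in a complete K\"ahler manifold with Ricci curvature at least $-1$. If $\Delta u=0$ or $\Delta u=u$ on this ball, then
\begin{equation}\label{eq:CY}
|\nabla u(x)|\leq Cr^{-1}\sup|u|,\qquad\text{and}\qquad|\nabla u(x)|\leq Cr^{-1}u(x)\ \text{ if }u>0.
\end{equation}
The equation $\Delta u=u$ reduces to the harmonic case by considering $u\cos t$ on the product with a line.

\section{D'Angelo's Form on Analytic Discs}\label{sec:discs}

Let $\Omega$ be a smooth, bounded, pseudoconvex domain. Let $\rho$ be a smooth defining function equal to the signed distance near $\partial\Omega$, and let $\delta(z)=|\rho(z)|$. For $a,b\in\mathbb{C}^n$ we write
\[
N\cdot a=2\sum\rho_{z_j}a_j,\qquad\nu=\overline N,\qquad L(a,b)=\sum\rho_{z_j\bar z_k}a_j\bar b_k,\qquad\alpha(a)=4\re L(\nu,a).
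\]
Near $\partial\Omega$, $\nu$ is the outer unit normal and $d\rho(a)=\re N\cdot a$. Up to normalization, $\alpha$ is D'Angelo's form. We measure the distance from $a$ to the null space of the Levi-form by the seminorm
\[
[a]=[a]_z=\delta(z)|a|+|N\cdot a|+\sup\{|L(b,a)|:|b|=1,\ N\cdot b=0\}.
\]
Pseudoconvexity and the Cauchy-Schwarz inequality give, near $\partial\Omega$,
\begin{equation}\label{eq:psc}
L(a,a)\geq c[a]^2-C\left(\delta(z)|a|^2+|a||N\cdot a|\right).
\end{equation}
If $z_t=z+tu$ and $a_t=a+tb$, with $a,b,u$ bounded, it follows that at $t=0$
\begin{equation}\label{eq:glaeser}
\left|\tfrac{d}{dt}L_{z_t}(a_t,a_t)\right|\leq C\left(([a]+\delta(z))^{1/2}+\left|\tfrac{d}{dt}\rho(z_t)\right|+\left|\tfrac{d}{dt}N(z_t)\cdot a_t\right|\right).
\end{equation}
To see this, use $L_z(a,a)\leq C[a]$ and compare Taylor's formula with \eqref{eq:psc} at $t=\pm c([a]+\delta(z))^{1/2}$.

The last assertion of the next lemma is a quantitative form of the fact that $\alpha$ is closed on the null space of the Levi-form \cite{BS93}.

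\begin{lem}\label{lem:twist}
Let $q$ be near $\partial\Omega$, and let $v$ be a bounded vector with $N(q)\cdot v=1$. There is a holomorphic quadratic polynomial $p$ with bounded coefficients such that $S=p\,N\cdot v$ satisfies
\begin{align*}
S(z)&=1+4\re L_q(v,z-q)+O(|z-q|^2),\\
|\im S(z)|&\leq C\left(|z-q|^3+|z-q|^{3/2}[z-q]_q^{1/2}\right).
\end{align*}
Moreover, $|d\alpha_q(a,b)|\leq C([a]+[b]+\delta(q))^{1/2}$ when $|a|,|b|\leq1$.
\end{lem}

\begin{proof}
Choose $p$ with $p(q)=1$ so as to remove the pluriharmonic terms of degrees $1$ and $2$ from $\im S$. Then $\im S=\Theta(z-q,z-q)+O(|z-q|^3)$ with $\Theta$ Hermitian. At $q$ we have $dS=2\re\dbar S=4\re L(v,\cdot)$. The derivative of $\rho(z+itp(z)v)$ at $t=0$ is $-\im S(z)$, which vanishes to second order at $q$. Applying \eqref{eq:glaeser} with $u=iv$ and $b=i\,\partial p(a)v$ gives $|\Theta(a,a)|\leq C|a|^{3/2}[a]^{1/2}$. This proves the estimates for $S$.

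Now take $v=\nu(q)$. The $(0,1)$-component of $\alpha$ is $\dbar\log S+2L(k,\cdot)$, where $k=\nu-v/(N\cdot v)$. Since $k(q)=0$ and $N\cdot k\equiv0$, the first derivatives of $k$ at $q$ are complex tangential. Hence $d\alpha(a,b)=2i\ddbar(\im S)(a,b)+O([a]+[b])$ at $q$, and we polarize the estimate for $\Theta$.
\end{proof}

\begin{lem}\label{lem:null}
Let $f:B(x,r)\to\Omega$ be holomorphic on a ball as in \eqref{eq:CY}, with $\delta\circ f\leq\delta_0$ small. For a unit tangent vector $X$ at $x$ we have $|df(X)|\leq C/r$ and $[df(X)]\leq C\delta_0^{1/6}/r$.
\end{lem}

\begin{proof}
We may assume $r=1$. Put $k=f-f(x)$, and evaluate $N$, $L$ and $[\,\cdot\,]$ at $f(x)$. Let $s=\delta_0^{1/3}$. On $B(x,4s)$ we have $k=O(s)$ and $\re N\cdot k=O(s^2)$, so $N\cdot k=O(s^2)$ on $B(x,2s)$ by \eqref{eq:CY}. There \eqref{eq:psc} gives $L(k,k)\geq c[k]^2-Cs^3$. By Taylor's formula, $L(k,k)$ differs by $O(s^3)$ from a pluriharmonic function vanishing at $x$. Harnack's inequality now gives $[k]^2\leq Cs^3$ on $B(x,s)$. Applying \eqref{eq:CY} to linear functions of $k$, we obtain $[df(X)]\leq Cs^{1/2}$.
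\end{proof}

The next lemma is related to estimates for the Kobayashi metric in the normal direction; see \cite{FL,Fu}.

\begin{lem}\label{lem:harnack}
Let $f:\mathbb{D}\to\Omega$ be holomorphic and $\delta=\delta(f(0))$. On $|\zeta|\leq\frac12$, every derivative of $\rho\circ f$ is $\lesssim\delta$, and $\delta\circ f\approx\delta$. On $\mathbb{D}$, $\delta(f(\zeta))\gtrsim(1-|\zeta|)^C\delta$.
\end{lem}

\begin{proof}
By \cite{DF}, $(\delta\circ f)^\eta$ is comparable to a positive superharmonic function for some $\eta>0$. Its integral is therefore at most $C\delta^\eta$. All derivatives of $\rho\circ f$ are uniformly bounded on $|\zeta|\leq\frac34$. Interpolation between $L^\eta$ and $C^K$, with $K$ arbitrarily large, gives the upper bounds. Exchanging $0$ and $\zeta$ gives $\delta\circ f\approx\delta$. The last assertion is Hopf's lemma for the superharmonic function.
\end{proof}

We can now slide a disc parallel to the boundary.

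\begin{lem}\label{lem:slide}
In Lemma \ref{lem:harnack}, suppose that $\delta\circ f\leq\delta^a$ for a fixed $a>0$. Let $h(\zeta)=\int_0^\zeta f^*\alpha$ and $\psi=e^{-h}\,\delta\circ f$. On $|\zeta|\leq1-1/R$ the following hold.
\begin{enumerate}
\item $|h|\leq C\log R$ and $dh=f^*\alpha+\E$.
\item There are holomorphic maps $\ell,v$ into $\mathbb{C}^n$, bounded by $R^C$, such that $\ell\cdot v=1$, $\ell(0)=N(f(0))$, and $e^{-h}N\circ f=\ell+\E$ in the $C^1$ norm.
\item For any such $v$ and $|\sigma|\leq\delta^{a/2}$, we have $-e^{-h}\rho(f+i\sigma v)=\psi+\im\sigma+|\sigma|\E$.
\item $\psi$ is $1+\E$ times a positive superharmonic function.
\end{enumerate}
\end{lem}

\begin{proof}
We work on the slightly larger disc with $4R$ in place of $R$. We have $|f'|\leq C/(1-|\zeta|)$, and Lemma \ref{lem:null} gives $[f']=\E$. Thus $d(f^*\alpha)=\E$ by Lemma \ref{lem:twist}, and (1) follows. Also $L(b,f')=(N\cdot b)L(\nu,f')+\E$ for bounded $b$, which gives $\dbar(e^{-h}N\circ f)=\E$. Subtracting a Cauchy transform and a constant produces $\ell$, and interpolation gives the $C^1$ estimate. The corona theorem, whose bounds are polynomial in $\sup|\ell|$ and $1/\inf|\ell|$ \cite{Car}, produces $v$. Taylor's formula gives (3).

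For (4), put $A=\delta^{-c}\sup\psi$ with $c$ small. Let $r(\zeta)$ be the radius of the largest disc about $\sigma=iA$ on which $f(\zeta)+i\sigma v(\zeta)\in\Omega$. Pseudoconvexity makes $\log r$ superharmonic, and (3) gives $r=A+\psi+A\E$. Hence $A\log(r/A)=\psi+\E\sup\psi$. Finally, $\sup\psi\lesssim R^C\inf\psi$ by Lemma \ref{lem:harnack}.
\end{proof}

\section{The K\"ahler-Einstein Potential}\label{sec:KE}

By \cite{CY80,MY}, $\Omega$ has a unique complete K\"ahler metric $g=(\varphi_{j\bar k})$ with $\det(\varphi_{j\bar k})=e^\varphi$. Its Ricci curvature is $-1$, and it is biholomorphically invariant. (Lower Ricci bounds for $g$ are combined with \cite{DF} for a different purpose in \cite{Zim}.) We write $\xi=\partial\varphi$ and $m=|\xi|$. Norms without a subscript are Euclidean.

For large $K$, \eqref{eq:psc} shows that $\beta=-\log\delta(z)+K|z|^2$ is strictly plurisubharmonic. Near $\partial\Omega$ its complex Hessian is at least
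\[
c\left(|a|^2+[a]^2/\delta(z)+|N\cdot a|^2/\delta(z)^2\right).
\]
Apply the Schwarz lemma for volume forms \cite{MY} to $e^\beta$ and to inscribed balls. This gives
\[
\log(1/\delta(z))-C\leq\varphi\leq2n\log(1/\delta(z))+C.
\]
By \eqref{eq:CY}, $|a|\leq C|a|_g$. The bound on the determinant then gives $g\leq C\delta(z)^{-C}$, and hence $m\leq C\delta(z)^{-C}$. Since $\Delta\varphi=n$, we can apply \eqref{eq:CY} to $\varphi+C-\frac n2t^2$ on the product with a line. Thus $|\nabla\varphi|_g\leq C(\varphi+C)$, and $\log(1/\delta(z))$ varies by a bounded factor on unit $g$-balls near $\partial\Omega$.

For a holomorphic vector field $Y$, let
\[
m_Y=Y\cdot\xi+\dv Y.
\]
This is the divergence of $Y$ with respect to the volume form of $g$, so it does not depend on coordinates. Since $\partial m_Y/\partial\bar z_k=\sum_jY_j\varphi_{j\bar k}$, we have
\begin{equation}\label{eq:ham}
\Delta m_Y=m_Y,\qquad|Y|_g\leq C|\nabla m_Y|_g.
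\end{equation}

The next proof uses the doubling of variables from the theory of viscosity solutions \cite{CIL}, with a small exponent as in \cite{DF}.

\begin{lem}\label{lem:double}
There are $b,c>0$ such that, for small $s>0$, the conditions $|z'-z|\leq s$ and $\delta(z')\geq\delta(z)+s^{1+b}$ imply $\varphi(z')\leq\varphi(z)+s^c$.
\end{lem}

\begin{proof}
Let $\eta,b>0$ be small, $\eps=s^{b\eta/2}$, and $\omega=C-|z|^2\geq1$. For pairs $z,z'\in\Omega$ with $\chi=\delta(z')-\delta(z)>0$, set
\[
A=(|z'-z|/s)^\eta,\qquad B=(s^{1+b}/\chi)^\eta,
\]
\[
\Theta=(1-\eps)\varphi(z')+\eps\beta(z')-\varphi(z)-\eps\omega(z)(A+B).
\]
It suffices to show that $\Theta\leq C\eps\log(1/s)$. Since $\delta(z')\geq\chi$, $\Theta$ tends to $-\infty$ as $\chi\to0$ or $z\to\partial\Omega$. Consider a maximum point, at which we may assume $\Theta>0$. There
\[
\chi\geq s^{1+2b},\qquad d:=|z'-z|\leq s^{1-b},\qquad\eps B\leq C\log(1/s).
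\]
It is now enough to prove $\varphi(z')\leq\varphi(z)+C\eps$ at this point. If $\delta(z')\geq s^{20b}$, this follows from the polynomial bound on $m$, provided that $b$ is small.

Otherwise, define the affine map
\[
\Gamma(x)=x+z'-z+\big((N(z)-N(z'))\cdot(x-z)\big)\nu(z'),
\]
and restrict all functions to the pairs $(x,\Gamma(x))$. For a unit vector $a$, put $a'=\Gamma'a=a+O(d)$. Then $N(z')\cdot a'=N(z)\cdot a$, so $d\chi=0$ at $x=z$. Apply \eqref{eq:glaeser} on the segment from $(z',a')$ to $(z,a)$. Since $d^2\leq\chi$, the complex Hessian of $\chi$ satisfies
\[
|L_z(a,a)-L_{z'}(a',a')|\leq C\big(\chi+d\,[a']_{z'}^{1/2}\big).
\]
The first two derivatives of $A$ are $O(\eta A)$. Hence the Hessian of $-\eps\omega(A+B)$ in the direction $a$ is at least
\[
\eps(1-C\eta)(A+B)-C\log(1/s)\,s^{-3b}[a']^{1/2}.
\]
The first term is positive for small $\eta$. As $\delta(z')\leq s^{20b}$, we have $[a']^{1/2}\leq s^{5b}(1+[a']^2/\delta(z'))$, so the Hessian of $\eps\beta\circ\Gamma$ absorbs the second term. At the maximum we must therefore have $(1-\eps)\Gamma^*g\leq g$. Taking determinants gives $\varphi(z')\leq\varphi(z)+C\eps$.
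\end{proof}

\begin{prop}\label{prop:KE}
Near $\partial\Omega$,
\[
\xi=mN+O(m^{1-c}),\qquad\frac{c}{\delta(z)}\leq m\leq\frac{C\log(1/\delta(z))}{\delta(z)},\qquad|\nabla\log m|_g\leq C.
\]
In particular, $|a|_g\leq Cm|a|$, and $\delta(z)\approx\delta(q)$ on the unit $g$-ball about $q$.
\end{prop}

\begin{proof}
Let $\delta=\delta(q)$, and let $M=M(r)$ be the supremum of $m$ on the $g$-ball $B(q,r)$. Apply \eqref{eq:CY} and \eqref{eq:ham} to constant fields. On $B(q,3r/4)$ we get $|a|_g\leq CM|a|/r$ and $|\nabla\xi|_g\leq CM/r$. By completeness, this ball contains the Euclidean ball of radius $cr^2/M$ about each point of $B(q,r/2)$. There the Euclidean derivatives of $\xi$ are $O(M^2/r^2)$. In particular,
\begin{equation}\label{eq:Mlower}
M(r)\geq cr^2/\delta.
\end{equation}

Fix a small $\eps>0$. Since $M(1)\leq\delta^{-C}$, there is $r\in[\delta^{2\eps},\delta^\eps]$ with $M(r)\leq C_\eps M(r/4)$. With $b,c$ from Lemma \ref{lem:double}, take $s=M^{-1-c/2}$. At each point of $B(q,r/2)$, every unit vector $a$ with $\re N\cdot a\leq-2s^b$ satisfies
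\[
2\re a\cdot\xi\leq s^{c-1}+CsM^2/r^2\leq CM^{1-c/4}.
\]
Thus $\dist(\xi,\mathbb{R}_+N)\leq M^{1-c'}$ on this ball. The function $u=\re\nu(q)\cdot\xi$ satisfies $\Delta u=u$ and $u\geq m/2-CM^{1-c'}$ there. Harnack's inequality for $u\cos t+CM^{1-c'}$ gives $M(r/4)\leq C(m(q)+M^{1-c'})$. Hence $M\leq Cm(q)$, and the first assertion holds at $q$.

Since this assertion holds everywhere near $\partial\Omega$, $u$ is comparable to $m$ on a $g$-ball of fixed radius. Now \eqref{eq:CY} gives the third assertion, and \eqref{eq:Mlower} gives $m\geq c/\delta$.

For the upper bound, let $U(\tau)=\varphi(q+i\tau\nu(q))$. This is subharmonic and $O(\log(1/\delta))$ on $|\tau|\leq\delta/2$. With $s=c/m(q)$ we have $U(0)\geq U(is)+c'$. Suppose that $l=Ks\log(1/\delta)\leq\delta/4$. Lemma \ref{lem:double} gives $U(t+2is)\leq U(is)+o(1)$ for real $|t|\leq l$. In the half-disc below this segment, the arc has harmonic measure $O(s/l)$ at $0$. Hence $U(0)\leq U(is)+o(1)+C/K$, which is impossible for large $K$.
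\end{proof}

\section{The Reflection Principle}\label{sec:reflection}

We now identify $\Omega_1$ and $\Omega_2$ by $F$, obtaining one K\"ahler manifold with two coordinate systems $z$ and $w=F(z)$. A subscript $j$ on $\delta,N,\nu,\alpha,\varphi,\xi,m$ refers to $\Omega_j$. By \cite{DF} and Hopf's lemma, $\delta_1^C\leq\delta_2\leq\delta_1^{1/C}$ near the boundary (see \cite{Ran}). Every statement below remains true with the indices exchanged.

Fix a small $y_0>0$. For $\delta_1(q)<y_0$, let $-H_2(q)$ be the integral of $\alpha_2$ along the inner normal of $\Omega_1$, from $q$ to the level $\delta_1=y_0$. Set
\[
\psi_2=e^{-H_2}\delta_2,
\]
and define $H_1$ and $\psi_1$ symmetrically. Cauchy's estimates give $\delta_1^C\leq\psi_2\leq\delta_1^{-C}$. From now on, $\delta=\delta_1(q)$.

\begin{lem}\label{lem:H}
Let $a$ be a tangent vector at $q$ such that either $|a|_g\leq1$ or $a=f'(0)$ for a holomorphic disc $f:\mathbb{D}\to\Omega_1$. For every $\eps>0$ and all sufficiently small $\delta$,
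\[
|(dH_2-\alpha_2)(a)|\leq\eps+C_\eps|dz(a)|.
\]
\end{lem}

\begin{proof}
Move $q$ in the direction $a$. By Stokes' theorem, the left-hand side is at most $C|dz(a)|$ plus the integral in $y$ of $|d\alpha_2(\nu_1,a-y\,d\nu_1(a))|$ at the points $q-y\nu_1(q)$.

At such a point, each of the vectors $(y+\delta)\nu_1$, $a$, and $y\,d\nu_1(a)$ is a derivative of a holomorphic map from a ball of fixed radius into $\{z\in\Omega_1:\delta_1\leq C(y+\delta)^{1/2}\}$. For $a$, we translate a small part of the given disc or $g$-ball by $-y\nu_1(q)$. For the others we use linear discs. Compose these maps with $F$ and apply Lemmas \ref{lem:null} and \ref{lem:twist}. The integrand is then $O((y+\delta)^{c-1})$, so a small interval $0\leq y\leq y_\eps$ contributes at most $\eps$. The remaining $y$ contribute at most $C_\eps|dz(a)|$.
\end{proof}

It follows that $\psi_2$ is constant, in the sense of $\approx$, on unit $g$-balls. If $q,q'$ lie on an analytic disc at hyperbolic distance at most $\log R$, then Lemma \ref{lem:harnack} also gives
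\begin{equation}\label{eq:psiHarnack}
R^{-C}\lesssim\psi_2(q')/\psi_2(q)\lesssim R^C.
\end{equation}

Let $v$ be a bounded vector with $N_1(q)\cdot v=1$, and take $p$ and $S$ from Lemma \ref{lem:twist}. Let $\Phi_\tau$ be the complex flow of
\[
Y=i\delta\,p(z)\,v.
\]
We call the curve $q_\tau=\Phi_\tau(q)$ the \textbf{fiber} of $(q,v)$. It lies in a complex line, and
\[
q_\tau=q+i\delta\tau v+O(\delta^2|\tau|^2),\qquad\delta_1(q_\tau)=\delta\big(1+\im\tau+O(\delta|\tau|^2)\big).
\]
Let $\HH(R)=\{|\tau|\leq R,\ \im\tau\geq0\}$. Let $h(\tau)$ be the integral of $\alpha_2$ along the fiber over $[0,\tau]$, and put
\[
M(\tau)=e^{h(\tau)}\frac{m_2(q_\tau)}{m_2(q)},\qquad V_\tau=\frac{e^{h(\tau)}}{m_2(q)}\,\Phi_\tau^*\big(\nu_2(q_\tau)\big).
\]
Here $\nu_2(q_\tau)$ is regarded as a constant vector field in the coordinates $w$, and $\Phi^*Z=(\Phi')^{-1}Z\circ\Phi$.

Lemma \ref{lem:slide} applies to $\tau\mapsto F(q_\tau)$ on the disc $|\tau+i-iR^4|<R^4-R^{-4}$, with a power of $R$ in place of $R$. By Proposition \ref{prop:KE}, $1/M$ is $\approx$ a positive superharmonic function. Lemma \ref{lem:H}, along a hyperbolic geodesic, gives $e^{h(\tau)}\approx e^{H_2(q_\tau)-H_2(q)}$. Together with Lemma \ref{lem:harnack}, Hopf's lemma, and the mean value inequality, this gives, on $\HH(R)$,
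\begin{gather}
M(\tau)\approx\frac{\psi_2(q)}{\psi_2(q_\tau)},\qquad\frac{M(\tau')}{M(\tau)}\lesssim1+\frac{|\tau-\tau'|^2}{(1+\im\tau)(1+\im\tau')},\label{eq:M}\\
\int_{-R}^R\frac{dt}{M(t)}\lesssim\frac{R}{M(iR)}.\label{eq:mean}
\end{gather}

The flow agrees to first order with the sliding of discs. Let $f$ be as in Lemma \ref{lem:slide}, let $|\ell\cdot v|\geq c$, and take $v(\zeta)=v/(\ell(\zeta)\cdot v)$. Suppose that $|\zeta|\leq\frac12$, $f(\zeta)=q_\tau$, and $f(\zeta)+i\sigma v(\zeta)=q_{\tau'}$, with $\tau,\tau'\in\HH(R)$. Then
\begin{equation}\label{eq:slideflow}
d\Phi_{\tau'-\tau}(f'(\zeta))=f'(\zeta)+i\sigma v'(\zeta)+\delta\E.
\end{equation}
Indeed, the holomorphic factors $p\circ f$ and $1/(\ell\cdot v)$ both make the argument of $(N_1\circ f)\cdot v$ stationary at $\zeta$, up to $\E$. Their logarithmic derivatives therefore agree up to $\E$.

Finally, for a holomorphic field $Z$ we have
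\begin{equation}\label{eq:transport}
m_Z\circ\Phi_\tau=m_{\Phi_\tau^*Z}+\Phi_\tau^*Z\cdot\partial\chi_\tau,\qquad\chi_\tau=\varphi_1\circ\Phi_\tau+\log|\det\Phi_\tau'|^2-\varphi_1,
\end{equation}
and $\chi_t=2\int_0^t(\re m_Y)\circ\Phi_s\,ds$ for real $t$.

\begin{prop}\label{prop:reflect}
There are constants $c_0>0$ and $K$ such that the following hold, with $R_0=\delta^{-c_0}$.
\begin{enumerate}
\item For $\tau\in\HH(R_0)$ and real $|t|\leq R_0$,
\[
m_{(\Phi_\tau)_*V_{\tau+t}}(q_\tau)=M(\tau+t)+O(1/R_0).
\]
\item There is a real polynomial $P$ of degree at most $2$ with $P(0)=1$ and $M(t)=P(t)+\E$ for real $|t|\leq R$. If $\tau\in\HH(R)$ and $a$ is a constant unit field in the coordinates $w$, then
\[
|\Phi_\tau^*a(q)|_g\lesssim R^Cm_2(q),\qquad m_{\Phi_\tau^*a}(q)=m_2(q)\big(P(\tau)e^{-h(\tau)}N_2(q_\tau)\cdot a+\E\big).
\]
\item On $\HH(2R_0)$, $V_\tau(q)$ differs from a vector-valued polynomial in $\tau$ of degree at most $K$ by $O(1/R_0)$ in the norm $|\cdot|_g$.
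\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: real times.} Let $R$ be a small fixed power of $1/\delta$, and let $\delta^{c_1}\leq r\leq R^{-2}$. Here $c_1$ is so small that the powers of $\delta$ gained in the preceding estimates are at most $r^3$. Define
\[
T_0=\{q_\tau:\tau\in\HH(R)\},\qquad T_{k+1}=\{\Phi_t(x):-R\leq t\leq R,\ \dist_g(x,T_k)<r\}.
\]
For fixed $k$, induction shows that on $T_k$
\[
\delta\lesssim\delta_1\lesssim R\delta,\qquad|z-q|\lesssim r,\qquad[z-q]_q\lesssim r^2,\qquad m_2\lesssim R^{C(k+1)}m_2(q).
\]
For the third estimate, integrate Lemma \ref{lem:null} along $g$-geodesics of length less than $r$, on which the seminorm differs from $[\,\cdot\,]_q$ by $O(r)$. For the fourth, apply Lemma \ref{lem:harnack} to $F$ on lines parallel to $v$.

Lemma \ref{lem:twist} gives $|\im S|\lesssim r^{5/2}$ on $T_k$. Hence $|\re m_Y|\lesssim r^{5/2}$ by Proposition \ref{prop:KE}, and $|\nabla\re m_Y|_g\lesssim r^{3/2}$ by \eqref{eq:CY}. Let $A_k$ be the supremum of $|\Phi_t^*a|_g/m_2(q)$ over $T_k$, $|t|\leq R$, and $|a|=1$. When $\dist_g(x,T_k)<r$, \eqref{eq:transport} gives
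\begin{equation}\label{eq:realtime}
|m_{\Phi_t^*a}(x)-m_a(\Phi_tx)|\lesssim Rr^{3/2}A_{k+1}m_2(q).
\end{equation}
By \eqref{eq:CY} and \eqref{eq:ham},
\[
A_k\lesssim r^{-1}R^{C(k+2)}+Rr^{1/2}A_{k+1}.
\]
We also know that $A_k\leq\delta^{-C}$, with $C$ independent of $k$. Take $r=R^{-C'}$ with $C'$ large, and iterate finitely many times. This gives $A_1\lesssim R^{C''}$, with $C''$ independent of $R$.

The sets $T_k$ shrink with $r$, so this bound persists for $r=\delta^{c_1}$, which we fix from now on. Take $R=R_0^2$, with $c_0$ so small that all the factors $R^C$ below are absorbed by $r^{-1/4}$. Then \eqref{eq:realtime} with $k=0$ has error $O(E)$, where $E=r^{5/4}m_2(q)$. This and Proposition \ref{prop:KE} prove (1).

\emph{Step 2: reflection.} Fix $x\in B(q,r)$, and define $\mu(\tau)\in\mathbb{C}^n$ by $\mu(\tau)\cdot a=m_{\Phi_\tau^*a}(x)$. It is holomorphic on $\HH(R)$, where $|\mu|+|\mu'|\leq\delta^{-C}$. Lemma \ref{lem:slide}, applied to $\tau\mapsto F(\Phi_\tau x)$, gives functions $h_x,\ell_x,v_x$. By \eqref{eq:realtime} and Proposition \ref{prop:KE},
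\[
\mu(t)=e^{h_x(t)}m_2(\Phi_tx)\,\ell_x(t)+O(E)\qquad(-R\leq t\leq R).
\]
Put $\pi=\mu\cdot v_x$. Then $\im\pi$ and $\mu-\pi\ell_x$ are $O(E)$ on $[-R,R]$. The arc of $\HH(R)$ has harmonic measure $O(1/R_0)$ at points of $\HH(2R_0)$. By the two constants theorem, $\mu-\pi\ell_x=O(E)$ on $\HH(2R_0)$.

Extend $\pi$ to the lower half-disc by $\overline{\pi(\bar\tau)}$. The jump $2i\im\pi$ is $O(E)$ and has derivative at most $\delta^{-C}$, so its Cauchy integral is $O(E\log(1/\delta))$ on $|\tau|\leq R/2$. After subtracting this integral we have a holomorphic function on $|\tau|<R/2$ bounded by $\delta^{-C}$. On $|\tau|\leq2R_0$, it differs by $O(1)$ from its Taylor polynomial of some fixed degree $K$. Absorbing the logarithm, we obtain a real polynomial $P_x$ of degree at most $K$ with
\begin{equation}\label{eq:mu}
\mu(\tau)=P_x(\tau)e^{-h_x(\tau)}N_2(\Phi_\tau x)+O(E)\qquad\text{on }\HH(2R_0).
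\end{equation}

For $x=q$, \eqref{eq:M} gives $M(t)\lesssim1+t^2$ on $[-R_0,R_0]$. The coefficient of $\tau^j$ in $P_q/m_2(q)$ is therefore $\lesssim R_0^{2-j}$. On a smaller half-disc, the terms with $j\geq3$ contribute $\E$. This gives the formulas in (2). The bound on $|\Phi_\tau^*a(q)|_g$ was proved in Step 1 for real $\tau$, and the two constants theorem extends it to complex $\tau$.

\emph{Step 3: the vectors.} Let $p_\tau,S_\tau$ be given by Lemma \ref{lem:twist} for $\Omega_2$, the point $F(q_\tau)$, and the vector $\nu_2(q_\tau)$. Put
\[
\widetilde V_\tau=e^{h(\tau)}\Phi_\tau^*\big(p_\tau\nu_2(q_\tau)\big),
\]
so that $\widetilde V_\tau(q)=m_2(q)V_\tau(q)$. By \eqref{eq:mu},
\[
m_{\widetilde V_\tau}(x)=P_x(\tau)e^{h(\tau)-h_x(\tau)}S_\tau(F(\Phi_\tau x))+O(E).
\]
Let $\gamma$ be a minimizing geodesic from $q$ to $x$. Since $\im S=O(|z-q|^2)$, the maps $F\circ\Phi_\tau$ are holomorphic on $B(q,1/R)$, and Lemma \ref{lem:null} applies to them. Lemma \ref{lem:twist} and Stokes' theorem on $\gamma\times[0,\tau]$ give
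\begin{align*}
\log S_\tau(F(\Phi_\tau x))&=\int_{\Phi_\tau\gamma}\alpha_2+O(r^2R^C),\\
h_x(\tau)-h(\tau)&=\int_{\Phi_\tau\gamma}\alpha_2-\int_\gamma\alpha_2+O(r^2R^C).
\end{align*}
Thus $m_{\widetilde V_\tau}(x)=\exp(\int_\gamma\alpha_2)P_x(\tau)+O(E)$, and the first factor does not depend on $\tau$.

Let $l_j$ be the Lagrange polynomials for $K+1$ equally spaced points $t_j\in[-R_0,R_0]$. The holomorphic field $X=\widetilde V_\tau-\sum_jl_j(\tau)\widetilde V_{t_j}$ then satisfies $m_X=O(E)$ on all of $B(q,r)$. By \eqref{eq:CY} and \eqref{eq:ham}, $|X(q)|_g\leq Cr^{1/4}m_2(q)$. This proves (3).
\end{proof}

\begin{rem}\label{rem:degree}
We use (3) as follows. Let $\mathcal{L}$ be a linear map on the tangent space at $q$ with $|\mathcal{L}X|\lesssim R^C|X|_g$. Suppose that for some $\tau_1\in\HH(R)$, some integer $k\geq0$, and some fixed $0<c\leq c_0$,
\[
|\mathcal{L}V_{\tau_1+t}|\lesssim R^C(1+|t|)^{k+1/2}\qquad\text{for real }|t|\leq\delta^{-c}.
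\]
Estimating coefficients as in Step 2, we see that $\mathcal{L}V_\tau$ is a polynomial of degree at most $k$ on $\HH(R)$, up to $\E$.

The main example is $\mathcal{L}=d(F\circ\Phi_s)$ with $s\in\HH(R)$. The map $F\circ\Phi_{s-t}$ is holomorphic and bounded on a $g$-ball about $q_t$ of radius $\gtrsim(R+|t|)^{-1/2}$. Hence $\mathcal{L}$ has norm $\lesssim R^{1/2}$, and
\begin{equation}\label{eq:growth}
|d(F\circ\Phi_s)V_t|\lesssim(R+|t|)^{1/2}M(t)\qquad(|t|\leq R_0).
\end{equation}
\end{rem}

\section{Nearly Commuting Flows}\label{sec:tube}

With $P$ from Proposition \ref{prop:reflect}, define
\[
\kappa(q,v)=|P'(0)|+|P''(0)|.
\]
At another point $x$, we write $\kappa(x)$ for $\kappa(x,v/(N_1(x)\cdot v))$. Fix a power $T$ of $1/\delta$, so small that the errors $\E$ encountered so far are at most $T^{-10}$ when $R=T^2$. This includes the error in Remark \ref{rem:degree} with $c=c_0$.

\begin{lem}\label{lem:tube}
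Fix $a>0$, and let $R$ be small depending on $a$. Let $\tau_*=t_*+iy_*$ with $|t_*|\leq T$ and $4\leq y_*\leq R$, and suppose that $\kappa(q_{\tau_*})\leq\delta^a$. Then there is a real number $\lambda$ such that for $0\leq y\leq y_*/4$ and real $|t|\leq T$, both of
\[
|M(t_*+iy)-\lambda\delta\,m_1(q_{t_*+iy})|\qquad\text{and}\qquad|d(F\circ\Phi_{t+iy})(iV_{\tau_*}-\lambda Y)(q)|
\]
are $\lesssim M(\tau_*)+\big(M(\tau_*)M(t_*+iy)\big)^{1/2}$.
\end{lem}

\begin{proof}
Put $x_*=q_{\tau_*}$ and $\delta_*=\delta_1(x_*)$. Consider the normal disc of $\Omega_2$,
\[
f(\sigma)=F^{-1}\big(F(x_*)+i\sigma\delta_2(x_*)\nu_2(x_*)\big),\qquad\sigma=\sigma_1+i\sigma_2,\quad|\sigma|<\tfrac12.
\]
Apply Lemma \ref{lem:slide} to $f$ in $\Omega_1$, with $v(\sigma)=v/(\ell(\sigma)\cdot v)$ for small $\sigma$. Divide $\psi$ by $\delta_*$, so that $\psi(0)=1$. By Lemma \ref{lem:harnack}, all derivatives of $\psi$ are $\lesssim1$. Choose a small $\sigma_0\approx1$ with $\sigma_0|\nabla\psi|\leq1/100$ on $|\sigma|\leq4\sigma_0$. Define
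\[
\Gamma(\sigma,\tau)=f(\sigma)+i\tau\delta_*v(\sigma),\qquad D=\psi(\sigma)+\im\tau,
\]
\[
u(\sigma,\tau)=\varphi_1(\Gamma(\sigma,\tau))-\log|\det F'(f(\sigma))|^2.
\]
When $|\tau|\leq4T$ and $D\geq1/T$, the distance $\delta_1\circ\Gamma$ is comparable to $\delta_*D$. There $u$ is plurisubharmonic. It is also $O(\log(1/\delta))$, since $\log|\det F'|^2=\varphi_1-\varphi_2$.

\emph{Step 1: $u$ is nearly independent of $\re\sigma$ and $\re\tau$.} Let $d$ be a small positive power of $\delta$, and let
\[
\mathcal{U}=\{|\sigma|\leq2\sigma_0,\ |\tau|\leq2,\ \im\tau\leq-\tfrac1{10},\ D\geq d\}.
\]
By hypothesis and \eqref{eq:M}, $\psi_2(\Gamma(0,t))\approx\psi_2(x_*)$ for real $|t|\leq T'=\min(T,\delta^{-a/2})$. For $(\sigma,\tau)\in\mathcal{U}$, the discs $\Gamma(\cdot,t)$ and $\Gamma(\sigma,\cdot)$ join $\Gamma(0,t)$ to $\Gamma(\sigma,\tau+t)$ by a path of hyperbolic length $O(\log(1/d))$. By \eqref{eq:psiHarnack}, the function $M$ for the fiber through $x=\Gamma(\sigma,\tau)$ is $\lesssim d^{-C}$ on $|t|\leq cT'$. Thus $\kappa(x)\lesssim d^{-C}/T'$. Choose the exponent of $d$ so small that this bound, and the errors $\E$ with $R=3/d$, are at most $d^{20}$.

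The fiber through $x$ reaches $f(\sigma)$ at a time $\tau'\in\HH(3/d)$, where its polynomial equals $1+O(d^{18})$. By \eqref{eq:slideflow}, $\partial_\sigma\Gamma$ agrees, up to $\delta\E$, with the pullback $Z$ of $i\delta_2(x_*)\nu_2(x_*)$ under the flow of this fiber. Also $\partial_\sigma u=m_Z(x)+\E$, since the Jacobian term in $u$ supplies the divergence. Propositions \ref{prop:reflect}(2) and \ref{prop:KE} now give, on $\mathcal{U}$,
\begin{equation}\label{eq:du}
\partial_\sigma u=i\mu_2+O(d^{10}),\qquad\partial_\tau u=i\mu_1+O(d^{10}),
\end{equation}
where
\[
\mu_2=\delta_2(x_*)\,m_2(x)\exp\int_{f(\sigma)}^x\alpha_2,\qquad\mu_1=\delta_*\,m_1(x)\exp\int_0^\sigma f^*\alpha_1.
\]
The first integral is taken along $\Gamma(\sigma,\cdot)$. We have $0<\mu_2\lesssim1/D$ by \eqref{eq:M}, and $c/D\leq\mu_1\lesssim1/D$.

\emph{Step 2: $\psi$ is nearly independent of $\sigma_1$.} Let $\sigma$ minimize $\psi$ on a horizontal chord of $|\sigma|\leq2\sigma_0$. Put $\tau_j=i(jd-\psi(\sigma))$ for $j=1,2$. The function $u(\cdot,\tau_1)-u(\cdot,\tau_2)$ is at least $c$ at $\sigma$, and by \eqref{eq:du} it varies by $O(d^{10})$ along the chord. It would be $\lesssim d^{1/2}$ at a point where $\psi\geq\psi(\sigma)+d^{1/2}$. Hence $\psi$ varies by at most $d^{1/2}$ along the chord. By interpolation, all derivatives of $\psi$ involving $\partial_{\sigma_1}$ are $\lesssim d^{1/2}$ on $|\sigma|\leq\sigma_0$. Lemma \ref{lem:slide}(4) and the mean value inequality on small circles then give $\partial_{\sigma_2}^2\psi\leq\delta^c$.

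\emph{Step 3: convexity.} Let $|\sigma'|\leq\sigma_0/2$, $\lambda'=\partial_{\sigma_2}\psi(\sigma')$, and $1/(2R)\leq\eta\leq\frac12$. Suppose that $1/R\leq\varrho\leq\sigma_0/2$ and
\begin{equation}\label{eq:flat}
|\psi(\sigma'+\zeta)-\psi(\sigma')-\lambda'\im\zeta|\leq\eta/2\qquad(|\zeta|\leq\varrho).
\end{equation}
Then $D\geq\eta/2$ on the disc
\[
\zeta\mapsto\big(\sigma'+\zeta,\ i(\eta-\psi(\sigma'))-\lambda'\zeta\big),\qquad|\zeta|\leq\varrho.
\]
The restriction $U$ of $u$ to this disc is subharmonic. By \eqref{eq:du}, $|\partial U/\partial\re\zeta|\lesssim d^{10}$. The average of $U$ over $|\re\zeta|\leq d^5$ is therefore a function of $\im\zeta$ whose second derivative is at least $-1$. Since it is $O(\log(1/\delta))$, its derivative at $0$ is $\lesssim1/\varrho$ in absolute value.

By Proposition \ref{prop:reflect}(2), the image of our disc has $g$-speed $\lesssim R^C$. Proposition \ref{prop:KE} and Cauchy's estimates show that $\mu_1,\mu_2$ have Lipschitz constants $\lesssim R^C$ on it. If $R^Cd\leq1$, we can thus remove the averaging. At the center,
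\begin{equation}\label{eq:convex}
|\mu_2-\lambda'\mu_1|\lesssim1/\varrho.
\end{equation}

\emph{Step 4: the radius.} Condition \eqref{eq:flat} always holds with $\varrho\approx\eta^{1/2}$. Take $\eta$ to be a small fixed power of $\delta$. Since $\mu_2>0$, \eqref{eq:convex} gives $\partial_{\sigma_2}\psi\geq-\delta^c$ on $|\sigma|\leq\sigma_0/2$.

Now take $\sigma'=0$. By Step 2, $-\delta^c\leq\partial_{\sigma_2}\psi\leq\lambda'+\delta^c$ on the segment $[0,i\sigma_0/2]$. Interpolation shows that each derivative of $\psi$ at $0$ of positive order is $\lesssim|\lambda'|+\delta^c$. For every $k$, the left-hand side of \eqref{eq:flat} is therefore $\lesssim|\lambda'||\zeta|^2+|\zeta|^k+\delta^c$. When $R$ is small enough, we may take $1/\varrho\lesssim1+(|\lambda'|/\eta)^{1/2}$. Since $\mu_1\geq c/\eta$, \eqref{eq:convex} implies $|\lambda'|/\eta\lesssim1+\mu_2$. Hence
\[
|\mu_2-\lambda'\mu_1|\lesssim1/\varrho\lesssim1+\mu_2^{1/2}.
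\]
Adding a real number of modulus at most $2T$ to $\tau$ does not change $D$. At the center of any such translate of our disc, Cauchy's estimate gives $|dF(\partial_\sigma\Gamma-\lambda'\partial_\tau\Gamma)|\leq C/\varrho$.

Finally, take $\eta=(1+y)/(1+y_*)$, and put
\[
c_*=\delta_2(x_*)m_2(q)e^{-h(\tau_*)}\approx1/M(\tau_*),\qquad\lambda=\lambda'(1+y_*)/c_*.
\]
Up to errors that are $O(1)$ in the last two estimates, $\mu_2=c_*M(t_*+iy)$ and $\mu_1=(1+y_*)\delta m_1$. By \eqref{eq:slideflow}, $\partial_\sigma\Gamma$ and $\partial_\tau\Gamma$ are, to the same accuracy, the images under $d\Phi_{t+iy}$ of $ic_*V_{\tau_*}$ and $(1+y_*)Y$. Dividing by $c_*$ completes the proof.
\end{proof}

\section{Excluding Inversions}\label{sec:inversion}

A nonconstant polynomial $P$ is what one obtains from an inversion of the half-plane. We show that a fixed map $F$ cannot behave in this way arbitrarily near the boundary.

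\begin{prop}\label{prop:noinv}
There is $a>0$ such that $\kappa(q,v)\leq\delta_1(q)^a$ for all $q$ near the boundary and $|v|\leq2$.
\end{prop}

\begin{proof}
We work with sequences of points $q$ tending to the boundary, and suppress the index. The relations $\lesssim$, $\approx$, and $o(\cdot)$ refer to the sequence. If the proposition fails, there is a sequence with $\kappa\gtrsim1$.

\emph{Step 1: inverting sequences.} By \eqref{eq:M}, $(\delta_1\psi_2)(q)\lesssim(\delta_1\psi_2)(q_{iR})$. Finitely many such steps bring us to a point with $\delta_1\geq\delta^x$, for any fixed $x>0$. There $\delta^{Cx}\leq\delta_1\psi_2\leq\delta^{-Cx}$. Hence $\delta_1\psi_2\lesssim1$ always. Call a sequence \textbf{inverting} if $\delta_1\psi_2\approx1$. We claim that this is equivalent to $\kappa(q,v)\gtrsim1$, and that it implies
\begin{equation}\label{eq:inv}
M(\tau)\approx\frac{|\tau+i|^2}{1+\im\tau}\qquad\text{on }\HH(2T).
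\end{equation}

Suppose $\kappa\gtrsim1$. Since $P(0)=1$ and $P+\E>0$ on the real segment, $P''(0)\gtrsim1$. Then \eqref{eq:inv} follows from \eqref{eq:M}. For $y=T^{1/2}$, \eqref{eq:inv} shows that $\kappa(q_{iy})\gtrsim1$ and $(\delta_1\psi_2)(q_{iy})\approx(\delta_1\psi_2)(q)$. Iterating as above, we find that the sequence is inverting. Conversely, an inverting sequence has $M(iT)\gtrsim T$. Then $\int_{-T}^Tdt/M\lesssim1$ by \eqref{eq:mean}, which forces $\kappa\gtrsim1$.

An inverting sequence remains inverting when we move it a bounded distance in the metric $g$ or along analytic discs. By \eqref{eq:inv}, the same is true when we replace $q$ by $q^\eps=q-\delta^{1-\eps}\nu_1(q)$, for small $\eps$.

\emph{Step 2: an extremal sequence.} Fix $\eps_0>0$, very small compared with the exponent of $T$. Write $l=\log(1/\delta)$ and define
\[
J(q)=\frac1{\eps_0}\int_0^{\eps_0}|F(q^\eps)|^2d\eps,\qquad\Lambda(q)=\frac{\log\delta_2(q)}{\log\delta_1(q)}+\gamma\left(J(q)-\frac{\varphi_1(q)}{l}\right).
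\]
The expression in parentheses is bounded. Fix $\gamma>0$ so that the second term of $\Lambda$ has modulus at most $\eps_0/4$. A diagonal argument gives an inverting sequence on which $\Lambda$ tends to the largest possible limit $\Lambda^*$.

The value of $J$ changes by $o(1)$ if we replace $\nu_1(q)$ by a bounded vector $v'$ with $|N_1\cdot v'|\geq c$ and $\arg(N_1\cdot v')=o(1)$. This follows from Cauchy's estimates on the polydiscs of normal radius $c\delta_1$ and tangential radius $c\delta_1^{1/2}$. Together with \eqref{eq:CY} and the bound $|\nabla\varphi_1|_g\leq Cl$, it shows that moving $q$ by $g$-distance $o(1)$ changes $\Lambda$ by $o(1)$.

We use this freedom once. Let $\nu_0=\nu_1(q)$. For $\delta\leq b\leq\delta^{1/2}$, the function $u_b(x)=\varphi_1(x-b\nu_0)$ is subharmonic and $O(l)$ on $B(q,2/l)$. By Caccioppoli's inequality and Bishop-Gromov volume comparison, the mean of $|\nabla u_b|_g^2$ on $B(q,1/l)$ is $O(l^4)$. We average in $\log b$ and move $q$ within this ball. In this way we can arrange that
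\begin{equation}\label{eq:typical}
|\nabla u_b(q)|_g\leq l^3
\end{equation}
for all $b$ outside a set of logarithmic measure $o(l)$. We use the fiber of $(q,v)$ with $v=\nu_0/(N_1(q)\cdot\nu_0)$.

Let $\eps>0$ be small. Below, $K$ denotes constants which may depend on $\eps_0$ and $\gamma$ but not on $\eps$. From the definition of $\Lambda$ and Lemma \ref{lem:harnack},
\[
\left|\Lambda(q^\eps)-\Lambda(q)-\gamma\,\frac{\varphi_1(q)-\varphi_1(q^\eps)}{l}\right|\leq K\eps+o(1).
\]
Since $\varphi_1$ decreases along the inner normal, maximality gives
\begin{equation}\label{eq:nearmax}
\varphi_1(q)-\varphi_1(q^\eps)\leq(K\eps+o(1))\,l,\qquad\Lambda(q^\eps)\geq\Lambda^*-K\eps-o(1).
\end{equation}
By Proposition \ref{prop:KE}, $\varphi_1$ changes by $o(1)$ from $q_{iy}$ to $q_{T+iy}$. Hence
\[
\int_0^{\delta^{-\eps}}\delta\,m_1(q_{T+iy})\,dy\leq K\eps l.
\]
We can therefore choose $b\in[\delta^{1-\eps/2},\delta^{1-\eps}]$ such that \eqref{eq:typical} holds and the point $q'=q-b\nu_0=q_{\tau_1}$, $\tau_1=t_1+iy_1$, satisfies
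\begin{equation}\label{eq:goodheight}
y_1\delta\,m_1(q_{T+iy_1})\leq K.
\end{equation}
Note that $t_1=o(y_1)$ and $\Lambda(q')\geq\Lambda^*-K\eps-o(1)$.

\emph{Step 3: an upper bound for $M(\tau_1)$.} Let $\tau_*=T+iy_*$ with $y_*=\delta^{-10\eps_0}$. By \eqref{eq:inv}, $M(\tau_*+t)\approx M(\tau_*)$ for $|t|\leq T/2$, so $\kappa(q_{\tau_*})\leq T^{-1/2}$. Our choice of $\eps_0$ allows us to apply Lemma \ref{lem:tube}. Write its constant as $\lambda T^2$. For $1\leq y\leq\delta^{-2\eps_0}$, its error is $\lesssim T^2(yy_*)^{-1/2}$. Hence
\begin{equation}\label{eq:far}
M(T+iy)=(1+o(1))\lambda T^2\delta\,m_1(q_{T+iy}),
\end{equation}
and $\lambda$ is positive with $\lambda\approx1$.

Consider $Q(\tau)=m_{V_\tau}(q)+V_\tau\cdot\partial\chi_{\tau_1}(q)$. We have $\Phi_{\tau_1}'=I+O(\delta y_1)$, so $\partial\chi_{\tau_1}(q)$ differs from $\partial u_b(q)-\xi_1(q)$ by a covector of Euclidean norm $O(l)$. By \eqref{eq:typical}, $|\partial\chi_{\tau_1}(q)|_g\lesssim1$, and so $|Q(0)|\lesssim1$.

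By \eqref{eq:transport} and Proposition \ref{prop:reflect}(1), $Q(\tau_1+t)=M(\tau_1+t)+O(1/R_0)$ for real $|t|\leq R_0$. Remark \ref{rem:degree} now shows that on $\HH(2T)$, up to a negligible error,
\[
Q(\tau)=A(\tau-iy_1)^2+A'(\tau-iy_1)+A''
\]
with real coefficients. Taking $\tau=0$ gives $|A'|\lesssim1/y_1$ and $|A''-Ay_1^2|\lesssim1$. Taking $\tau=T+iy_1$ and using \eqref{eq:goodheight} and \eqref{eq:far} gives $A\leq K\lambda/y_1$. Taking $\tau=\tau_1$, we conclude that
\begin{equation}\label{eq:Mupper}
M(\tau_1)\leq K\lambda y_1.
\end{equation}

\emph{Step 4: a lower bound for a derivative.} Let $s=t_1+iy$ with $y_1^2\leq y\leq\delta^{-2\eps_0}$. Put
\[
F_s=dF(Y)(q_s),\qquad B_s(\tau)=i\,d(F\circ\Phi_s)V_\tau(q).
\]
By \eqref{eq:growth} and Remark \ref{rem:degree}, $B_s(\tau)=\beta_0+\beta_1\tau+\beta_2\tau^2$ on $\HH(2T)$, up to a negligible error, with coefficients $\lesssim y^C$. The map $F\circ\Phi_s$ is holomorphic on a $g$-ball of fixed radius, because $\arg s\to\pi/2$. Thus $\beta_0=O(1)$. Evaluating at $\tau_*$ and using the second estimate in Lemma \ref{lem:tube}, we find $\beta_2=\lambda F_s+o(\lambda/y)$. Finally, $|B_s(s)|=e^{h(s)}/m_2(q)=o(1)$. These three facts give
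\begin{equation}\label{eq:Blower}
|B_s(\tau_1)|=|\tau_1(\tau_1-s)\beta_2|+O(1)\geq c\lambda y_1\big(y|F_s|-o(1)\big).
\end{equation}

\emph{Step 5: the contradiction.} Consider the disc
\[
f(\sigma)=F^{-1}\big(F(q')+c\sigma\nu_2(q')/m_2(q')\big),\qquad|\sigma|<1.
\]
For small fixed $c$ it has bounded $g$-diameter, by Proposition \ref{prop:KE}. Its derivative at $0$ is $c\,d\Phi_{\tau_1}V_{\tau_1}/M(\tau_1)$. Let $v(\sigma)=v/(\ell(\sigma)\cdot v)$, which is bounded on a disc $|\sigma|\leq c'$ of fixed radius. By \eqref{eq:slideflow}, \eqref{eq:Mupper}, and \eqref{eq:Blower}, the holomorphic map
\[
\sigma\mapsto F\big(f(\sigma)-\delta(y-y_1)v(\sigma)\big)
\]
has derivative of length at least $y|F_s|/K-o(1)$ at $0$. Up to $o(1)$, $J(f(\sigma))$ is a logarithmic average of the squared moduli of such maps. Its mean over $|\sigma|=c'$ is therefore at least
\[
J(q')+\frac1{Kl}\int_{y_1^2}^{\delta^{-\eps_0}}(y|F_s|)^2\frac{dy}y-o(1).
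\]
The mean of $\varphi_1\circ f$ is $\varphi_1(q')+O(1)$, since $\varphi_2\circ f$ varies by $O(1)$ and $\varphi_1-\varphi_2$ is pluriharmonic. The first term of $\Lambda$ varies by $o(1)$ on the circle. Points of the circle form inverting sequences, so maximality shows that the normalized integral above is at most $K\eps+o(1)$.

The interval $1\leq y\leq y_1^2$ adds at most $K\eps$. Also, $y|F_s|$ differs by $o(1)$ from the corresponding derivative on the inner normal through $q$. Since $\eps$ is arbitrary, the Cauchy-Schwarz inequality shows that $F$ maps the segment from $q$ to $q^{\eps_0}$ to a curve of length $o(l)$. Thus $H_2(q^{\eps_0})=H_2(q)+o(l)$. Both sequences are inverting, so $(\delta_1\delta_2)(q^{\eps_0})\approx(\delta_1\delta_2)(q)$. If the first term of $\Lambda(q)$ is $\theta$, then the first term of $\Lambda(q^{\eps_0})$ is $(\theta+\eps_0)/(1-\eps_0)+o(1)$. By our choice of $\gamma$, $\Lambda(q^{\eps_0})\geq\Lambda^*+\eps_0/2-o(1)$, a contradiction.
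\end{proof}

\section{Continuous Extension}\label{sec:cont}

We now use fibers with $v=\nu_1(q)$. By Proposition \ref{prop:noinv}, $M(t)\approx1$ for real $|t|\leq R$. Then \eqref{eq:mean} gives $M(iR)\lesssim1$. Iterating as in Step 1 of the last proof, we obtain
\begin{equation}\label{eq:psibound}
\psi_2(q_t)\approx\psi_2(q)\quad(|t|\leq R),\qquad\psi_2\lesssim1,\qquad\psi_1\lesssim1.
\end{equation}

\begin{lem}\label{lem:reg}
For each $0<b<1$ there is $b'>0$ such that, near the boundary, $\psi_2(q)\leq\delta^b$ implies $|dF(\nu_1)(q)|\leq\delta^{b'-1}$.
\end{lem}

\begin{proof}
Choose $x>0$ such that $\psi_2\geq\delta^{b/4}$ where $\delta_1\geq\delta^{2x}$. Let $R=\delta^{-\eps}$, with $\eps$ small compared with $b$ and $x$. Let $q_{(j)}$ be the point on the inner normal through $q$ with $\delta_1=\delta R^j$. By \eqref{eq:M}, $\psi_2(q_{(1)})\lesssim R\delta^b$. Hence some $j\geq1$ with $\delta R^{j+1}\leq\delta^x$ satisfies
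\begin{equation}\label{eq:gain}
\psi_2(q_{(j+1)})\gtrsim R^{b/2}\psi_2(q_{(j)}).
\end{equation}

Use the fiber through $q_{(j-1)}$, and apply Lemma \ref{lem:tube} with $\tau_*=iR^2$. By \eqref{eq:gain}, $M(iR^2)\lesssim R^{-b/2}M(iR)\lesssim R^{-b/2}$. The first estimate of that lemma gives $\lambda\approx RM(iR)$ when $y=R$, and $\lambda\approx1$ when $y=0$. Thus $M(iR)\approx1/R$, so \eqref{eq:gain} holds with $j-1$ in place of $j$. After boundedly many steps we may assume $j=1$.

The second estimate of Lemma \ref{lem:tube} now gives
\[
|dF(Y)(q)|\lesssim|dF(V_{\tau_*})(q)|+R^{-b/4}.
\]
We have $M(t)\approx1$ on an interval $|t|\leq\delta^{-c}$ independent of $R$. By \eqref{eq:growth} and Remark \ref{rem:degree} with $k=0$, $dF(V_{\tau_*})=dF(V_0)+\E$. Since $|dF(V_0)|=1/m_2(q)$ and $Y(q)=i\delta\nu_1(q)$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:cont}
$F$ and $F^{-1}$ extend continuously to the closures.
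\end{prop}

\begin{proof}
Let $R$ be a small fixed power of $1/\delta$. Since $F$ is bounded, Green's formula on the fiber gives
\[
\int_{-R}^R\int_0^R(1+y)\left|\partial_\tau F(q_{t+iy})\right|^2dy\,dt\leq CR.
\]
So for some $|t|\leq R$, the path $F(q_{t+iy})$, $0\leq y\leq R$, has Euclidean length at most $C(\log R)^{1/2}$. The path has hyperbolic length $O(\log R)$ in the fiber, and length $O(\delta R)$ in the coordinates $z$. By Lemma \ref{lem:H} with the indices exchanged, $H_1$ changes by $o(\log R)$ along it. Meanwhile $\delta_1$ grows by a factor comparable to $R$. By \eqref{eq:psibound},
\[
\psi_1(q_t)\approx R^{-1}\psi_1(q_{t+iR})\lesssim R^{-1}.
\]

Next follow the inner normal of $\Omega_2$ from $F(q_t)$ until $\delta_2$ has grown by the factor $R^{1/2}$. By \eqref{eq:M}, $\psi_1\lesssim R^{-1/2}$ on this segment. Lemma \ref{lem:reg}, applied to $F^{-1}$, shows that the segment has length $o(1)$ in the coordinates $z$. By Lemma \ref{lem:H}, $H_2$ changes by $o(\log R)$ along it. Using \eqref{eq:psibound} again, we obtain
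\[
\psi_2(q)\approx\psi_2(q_t)\lesssim R^{-1/2}.
\]
This holds for every $q$ near the boundary. Lemma \ref{lem:reg} gives $|dF(\nu_1)|\leq\delta_1^{c-1}$, so $F$ converges uniformly along normals and extends continuously. The same argument applies to $F^{-1}$.
\end{proof}

\section{Smooth Extension}\label{sec:smooth}

Let $A^2$ denote the Bergman space and $W^k$ the $L^2$ Sobolev space. We use three known facts about a smooth, bounded, pseudoconvex domain.
\begin{enumerate}
\item For each $k$ there is $t>0$ such that the Bergman Projection $P_t$ with weight $e^{-t|z|^2}$ is bounded on $W^k$ \cite{Koh73}.
\item For holomorphic $f$, $\|\rho^kf\|\leq C\|f\|_{(W_0^k)^*}$ and $\|\rho^k\nabla^kf\|\leq C\|f\|$ \cite{Lig}.
\item For each $j$ there is a linear differential operator with smooth coefficients which takes any $b\in C^\infty(\overline\Omega)$ to a function vanishing to order $j$ on $\partial\Omega$ and having the same inner products with $A^2$ as $b$ \cite{Bel}.
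\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u=\det F'$. We show by induction on $k$ that $uF^\beta\in W^k(\Omega_1)$ for every multi-index $\beta$. This is clear for $k=0$. Let $k\geq1$, fix $t$ as in (1), and write $\rho=\rho_1$. Define $\mathcal{T}G=P_t(e^{t|z|^2}\rho^kG)$. By (2) and the Hahn-Banach theorem, $\rho^kG$ has the same inner products with $A^2$ as some element of $W_0^k$ of norm at most $C\|G\|$. Hence
\begin{equation}\label{eq:T}
\|\mathcal{T}G\|_{W^k}\leq C\|G\|,\qquad\|\mathcal{T}G\|\leq C\|\rho^kG\|.
\end{equation}
The same estimates hold for $\ell^2$-valued functions.

For a large parameter $s$, define the $\ell^2$-valued holomorphic functions
\[
E(w)=\left(s^{|\beta|/2}w^\beta/\sqrt{\beta!}\right)_\beta,\qquad X=u\,(E\circ F).
\]
Let $D$ be a smooth $(1,0)$ vector field on $\overline{\Omega_1}$ with $D\rho=1$ near the boundary. We claim that for $b\in C^\infty(\overline{\Omega_2})$ and $j\leq k$,
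\begin{equation}\label{eq:jet}
|D^j((b\circ F)X)-(b\circ F)D^jX|\leq C_bs^{-1/2}|D^jX|
\end{equation}
pointwise, with $C_b$ independent of $s\geq1$.

Fix $z$, and let $w_0=F(z)$. The functional $\mathcal{L}(b)=D^j(u\,b\circ F)(z)$ involves only holomorphic derivatives of $b$ at $w_0$ of order at most $j$, because $D\overline F=0$. Since $\langle E(w),E(w')\rangle=e^{s\,w\cdot\overline{w'}}$, we can write $E(w)=\omega(w)UE(w-w_0)$, with $U$ unitary and $\omega$ a holomorphic scalar function. Put $c_\beta=\mathcal{L}(\omega(w)(w-w_0)^\beta)$, which vanishes for $|\beta|>j$. Then
\[
|\mathcal{L}((w-w_0)^\gamma E)|^2=\sum_\beta|c_{\beta+\gamma}|^2\frac{s^{|\beta|}}{\beta!}\leq Cs^{-|\gamma|}|\mathcal{L}(E)|^2.
\]
Expanding $b$ at $w_0$ proves \eqref{eq:jet}. The same expansion bounds $|D^jX|$ by $C_s\sum_{|\beta|\leq j}|D^j(uF^\beta)|$. By the induction hypothesis, $D^jX\in L^2$ for $j<k$.

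Since $F^{-1}$ is continuous on $\overline{\Omega_2}$, we can choose $b\in C^\infty(\overline{\Omega_2})$ so that
\[
a=e^{-t|z|^2}-b\circ F
\]
is uniformly as small as we please. For $f\in A^2(\Omega_1)$, we have
\[
\int X\bar fe^{-t|z|^2}=\int u\,((bE)\circ F)\,\bar f+\int aX\bar f.
\]
In the first integral on the right, change variables, apply (3) to $bE$ with large $j$, and change back. Since $\delta_2\leq\delta_1^{1/C}$, this integral equals $\int\rho^kG_1\bar f$ for some $G_1\in L^2$.

In the second, insert a cutoff $0\leq\chi\leq1$ which equals $1$ near the boundary and is supported where $D\rho=1$. Since $D\bar f=0$, integrating by parts $k$ times gives
\[
\int\chi aX\bar f=\frac{(-1)^k}{k!}\int\rho^k\,(D+\dv D)^k(\chi aX)\,\bar f.
\]
There are no boundary terms, because $\rho^jD^j(aX)\in L^2$ by (2) and \eqref{eq:jet}. By \eqref{eq:jet}, the factor multiplying $\rho^k\bar f$ can be written $BD^kX+G_2$. Here $G_2\in L^2$, and $B$ is a measurable operator-valued function of norm at most $\sup|a|+C_bs^{-1/2}$. Altogether,
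\[
X=\mathcal{T}(BD^kX)+\mathcal{T}G\qquad\text{for some }G\in L^2.
\]

Choose first $b$ and then $s$. By (2) and \eqref{eq:T}, we can make the operator $Z\mapsto\mathcal{T}(BD^kZ)$ have norm at most $\frac12$ on both $A^2$ and $A^2\cap W^k$. Since $\mathcal{T}G\in W^k$, the Neumann series shows that $X\in W^k$. This completes the induction.

Thus $u$ and $uF$ are smooth on $\overline{\Omega_1}$. The same conclusion for $F^{-1}$ shows that $1/u$ is bounded. As in \cite{BL}, it follows that $F$ and $F^{-1}$ are smooth up to the boundary.
\end{proof}

\section{Consequences and Open Questions}\label{sec:end}

\begin{proof}[Proof of Corollary \ref{cor:inv}]
By Theorem \ref{thm:main}, composition with $F$ or $F^{-1}$ takes smooth defining functions to smooth defining functions. It also preserves plurisubharmonicity, so the two indices agree. The Bergman Projections satisfy $P_{\Omega_1}(u\,b\circ F)=u\,(P_{\Omega_2}b)\circ F$, and $u$ is smooth and nonvanishing on $\overline{\Omega_1}$. This gives the invariance of global regularity.

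Finally, $F$ preserves the set of infinite type points. On this set, the conditions defining a family of good vector fields $X_\eps$ (see \cite{Har}) bound $|X_\eps\rho|$ above and below, and require $\arg X_\eps\rho$ and $\partial\rho(\dbar X_\eps)$ to be small. Under $F$, the function $X_\eps\rho$ and the form $\partial\rho(\dbar X_\eps)$ are multiplied by a fixed positive smooth function. The conditions therefore hold for $F_*X_\eps$, after changing the constants and shrinking the neighborhoods.
\end{proof}

We used the invertibility of $F$ throughout, beginning with the invariance of the K\"ahler-Einstein metric. Our argument therefore does not show that branched proper maps extend smoothly. We also used infinitely many derivatives of the boundary in Lemmas \ref{lem:harnack} and \ref{lem:tube}, even to prove continuity. It would be interesting to know whether continuous extension already holds for pseudoconvex domains with $C^2$ boundary.

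\end{document}
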